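\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Set}{\mathsf{Set}}
\newcommand{\Fam}{\mathsf{Fam}}
\newcommand{\Univ}{\mathsf{Univ}}
\newcommand{\Name}{\mathsf{Name}}
\newcommand{\Pos}{\mathsf{Pos}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Eq}{\mathsf{Eq}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathsf{1}}
\newcommand{\supp}{\mathsf{sup}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\topu}{\mathsf{top}}
\newcommand{\sub}{\mathsf{sub}}
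\newcommand{\ML}{\mathsf{ML}}
\newcommand{\SG}{\mathsf{SG}}
\newcommand{\KPS}{\mathsf{KPS}}
\newcommand{\CA}{\Pi^1_2\text{-}\mathsf{CA}}
\newcommand{\BI}{\mathsf{BI}}
\newcommand{\inter}[1]{\llbracket #1\rrbracket}
\newcommand{\xs}{\mathit{xs}}
\newcommand{\ys}{\mathit{ys}}
\newcommand{\zs}{\mathit{zs}}
\newcommand{\ts}{\mathit{ts}}
\newcommand{\bs}{\mathit{bs}}

\title{Self-Graded Universes and $\Pi^1_2$-Comprehension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A new rule for forming universes in Martin-L\"of type theory is presented.
As in Setzer's hierarchy of Mahlo universes, a universe of a given degree
contains subuniverses of all lower degrees. The difference is that the
well-founded order on degrees is computed from the universe itself. We prove
that type theory with these \emph{self-graded universes} has exactly the
strength of $\Pi^1_2$-comprehension with bar induction: the two theories prove
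the same primitive recursive orders well-founded, and they have the same
$\Pi^0_2$ theorems. This lies far above the Mahlo and $\Pi_3$-reflecting
universes, and above the limit that Rathjen proposed for predicative
extensions of type theory. The lower bound is a direct interpretation of
classical set theory and uses no ordinal notations. The upper bound is a
realisability model in which universes are generated by non-monotone induction
on the natural numbers. Finally, assuming a weakly compact cardinal, we give a
set-theoretic model and prove that the theory has canonicity.
\end{abstract}

\section{Introduction}

A dependent type theory without impredicative quantification gets its strength
from the data types it can define, and above all from its universes. A
universe consists of a set $U$ of codes and a decoding function
$T:U\to\Set$~\cite{ML84}. The theory of inductive-recursive
definitions~\cite{Dyb00,DS99} explains how the two can be generated together,
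with the arity of a constructor computed by decoding earlier codes.

Universes become stronger when they are nested. Say we have a set $I$ of
degrees with a well-founded relation $\prec$. We can ask for a universe
$(U,T)$ of degree $i$, meaning one that has a code for a subuniverse of every
lower degree:
\begin{equation}\label{eq:tower}
\begin{array}{l}
c:(j:I)\to (j\prec i)\to U,\\[2pt]
T(c\,j\,r)=\text{the set of codes of a subuniverse of degree $j$.}
\end{array}
\end{equation}
If the subuniverse may also be required to be closed under any given operator
on the families in $U$, we obtain Setzer's Mahlo universe~\cite{Set00} and its
transfinite iterations.

How far can such principles be taken? Dybjer and Setzer~\cite{DS03} showed
that induction-recursion gives $\Set$ a Mahlo property. Ghani, Malatesta and
Nordvall Forsberg~\cite{GMN15} generalised induction-recursion to families
over an arbitrary category. Their definitions have stronger elimination
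principles, and are justified by the same Mahlo cardinal as the original ones.
The strongest universe constructions we know of are those of
Setzer~\cite{Set08}, which end with the autonomous Mahlo universe and the
$\Pi_3$-reflecting universe. They belong to a programme of proving strong
classical theories consistent by constructive means. For the basic universes
this programme is well understood~\cite{GR94}, and the Mahlo level is still
under study~\cite{DS24,Tak25}.

Between these universes and $\Pi^1_2$-comprehension there is a very large
gap, which contains the whole hierarchy of first-order reflection principles.
Rathjen~\cite{Rat05} has argued that $\Pi^1_2$-comprehension is an upper bound
for every extension of type theory that keeps to its predicative principles.
Intuitionistic theories at that level are known, by work of
M\"ollerfeld~\cite{Mol02} and Tupailo~\cite{Tup04}, but they reach it by
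postulating least fixed points for operators that need not be strictly
positive.

In this paper we cross the gap with a single rule for forming universes. We
replace the premise $j\prec i$ in \eqref{eq:tower} by
\[
R\,(U,T)\,j\,i,
\]
where $R$ is any function that assigns a well-founded relation on $I$ to each
family of sets. Thus each universe computes for itself which degrees count as
lower. The rule has only formation and introduction clauses with decoding
equations. Its shape is taken from set theory, where Arai~\cite{Ara10} uses
Mahlo operations iterated along locally interpreted relations to analyse
first-order reflection. We prove that the resulting type theory has exactly
the strength of $\CA+\BI$, that is, second-order arithmetic with
$\Pi^1_2$-comprehension and bar induction. The Mahlo operators turn out to be
unnecessary: the plain nesting of \eqref{eq:tower}, with the new premise,
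already has the full strength.

We begin by recalling universes and their ranks (Section~\ref{sec:universes}),
and then give the rule and state the main theorem (Section~\ref{sec:rule}).
From the rule we derive a closure principle for arbitrary transfinite
iterations (Section~\ref{sec:closure}). We apply it to interpret
Kripke--Platek set theory with $\Sigma_1$-separation, which gives the lower
bound (Section~\ref{sec:lower}). A realisability model gives the upper bound
(Section~\ref{sec:upper}). Last, we construct a set-theoretic model and use it
to prove canonicity (Section~\ref{sec:model}).

The constructions of Sections~\ref{sec:universes}--\ref{sec:lower} take place
in extensional type theory, with propositions read as types. Classical
reasoning occurs there only inside explicitly constructed Boolean algebras.
Sections~\ref{sec:upper} and~\ref{sec:model} take place in set theory. The
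weakly compact cardinal of Section~\ref{sec:model} plays no part in the main
theorem. We do not claim that the new rule is predicative, and we return to
this point in Section~\ref{sec:conclusion}.

\section{Inductive-recursive universes}\label{sec:universes}

Our base theory $\ML$ is extensional Martin-L\"of type theory, presented in a
logical framework. Types are closed under $\Pi$, $\Sigma$, $+$ and equality
types. There is a type $\Set$, whose elements are themselves types, called
\emph{sets} or \emph{small} types. It contains $\mathsf0$, $\one$, $\mathsf2$
and $\N$, and is closed under $+$, $\Sigma$, $\Pi$, $\Eq$ and $\W$. These set
formers are constants with their own constructors and eliminators. Where a
large version also exists the two are isomorphic, and we use the same notation
for both. Eliminators may target arbitrary types. For a type $D$ we put
\[
\Fam(D)=\Sigma(A:\Set).\,A\to D .
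\]
Finally, $\ML$ contains Aczel's type $\V$ of well-founded trees~\cite{Acz78},
with constructor $\supp:\Fam(\V)\to\V$ and the corresponding eliminator.

By a \emph{family} we always mean an element of some $\Fam(D)$, so families
are small. If $\xs=(A,h)$, then ``$x\in\xs$'' ranges over the $h(a)$ for
$a:A$. Likewise ``$t'\in t$'' ranges over the immediate subtrees of $t:\V$.
The union of a set-indexed collection of families is formed with $\Sigma$.

A relation ${\prec}:I\to I\to\Set$ on a set $I$ is \emph{well-founded} if
induction along it holds for all predicates $I\to\Set$. Equivalently, all
elements of $I$ are accessible. Accessibility is a small predicate, since
indexed inductive families are definable from $\W$-types in extensional type
theory~\cite{GH04}.

\begin{definition}\label{def:universe}
A \emph{universe} is a family $u=(U,T):\Fam(\Set)$ equipped with codes for
$\mathsf0,\one,\mathsf2,\N$ and operations on codes for
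$+,\Sigma,\Pi,\Eq,\W$, subject to the usual decoding equations. For example,
given $a:U$ and $b:Ta\to U$ there is a code $\hat\W(a,b):U$ with
$T(\hat\W(a,b))=\W(Ta,T\circ b)$.
\end{definition}

For any family $u=(U,T)$, the set of families \emph{in} $u$ and its decoding
map are
\[
\Fam_u=\Sigma(a:U).\,Ta\to U,\qquad T_*(a,b)=(Ta,T\circ b):\Fam(\Set).
\]

\begin{definition}\label{def:sub}
Let $u=(U,T)$ and $u'=(U',T')$ be universes.
\begin{enumerate}[label=(\roman*)]
\item $u$ is \emph{closed under} $f:\Fam(\Set)\to\Fam(\Set)$ if it comes with
a map $\hat f:\Fam_u\to\Fam_u$ such that $T_*\circ\hat f=f\circ T_*$.
\item $u'$ is a \emph{subuniverse} of $u$ if it comes with $c:U$ and
$e:U'\to U$ such that $Tc=U'$ and $T\circ e=T'$. We then define
$e_*:\Fam_{u'}\to\Fam_u$ by $e_*(a,b)=(e\,a,e\circ b)$.
\item Such a subuniverse is \emph{closed under} $g:\Fam_u\to\Fam_u$ if it
comes with a map $\hat g:\Fam_{u'}\to\Fam_{u'}$ such that
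$e_*\circ\hat g=g\circ e_*$.
\end{enumerate}
\end{definition}

A universe closed under $f$ is an algebra for an inductive-recursive functor
on $\Fam\,|\Set|$, in the terminology of \cite{GMN15}. Induction-recursion
therefore provides one for each $f$, and this is the Mahlo property of $\Set$
found in \cite{DS03}.

A subuniverse of a subuniverse is again a subuniverse. We shall also need that
subuniverses are smaller in a well-founded sense. For any family $u=(U,T)$,
define $\ev_u:\W(U,T)\to\V$ and the \emph{rank} $\rk\,u:\V$ by
\[
\ev_u(\supp(a,h))=\supp(Ta,\ev_u\circ h),\qquad
\rk\,u=\supp(\W(U,T),\ev_u).
\]

\begin{lemma}\label{lem:rank}
If $u'$ is a subuniverse of $u$, then $\rk\,u'$ and all its immediate subtrees
are immediate subtrees of $\rk\,u$.
\end{lemma}
\begin{proof}
Define $\bar e:\W(U',T')\to\W(U,T)$ by
$\bar e(\supp(a,h))=\supp(e\,a,\bar e\circ h)$. This is well typed because
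$T\circ e=T'$. By induction $\ev_u\circ\bar e=\ev_{u'}$, which proves the
claim about subtrees. The code $\hat\W(c,e)$ decodes to $\W(U',T')$, so
\[
\ev_u\bigl(\supp(\hat\W(c,e),\bar e)\bigr)
=\supp(\W(U',T'),\ev_{u'})=\rk\,u'.\qedhere
\]
\end{proof}

\section{Self-Graded Universes}\label{sec:rule}

\begin{definition}
A \emph{grading} consists of a set $I$ of \emph{degrees}, a function
\[
R:\Fam(\Set)\to I\to I\to\Set,
\]
and a proof that $R\,u$ is well-founded for every $u:\Fam(\Set)$. We write
$j\prec_u i$ for $R\,u\,j\,i$.
\end{definition}

\begin{definition}[The theories $\SG$ and $\SG_0$]\label{def:rule}
The theory $\SG$ extends $\ML$ by the following constants. Each takes a
grading as a parameter, which we suppress.
\begin{itemize}
\item There is a type of names for universes of degree $i$, and each name
denotes a universe:
\[
\frac{i:I}{\Univ(i)\ \mathsf{type}}\qquad\qquad
\frac{m:\Univ(i)}{|m|=(U_m,T_m)\text{ is a universe}}
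\]
\item There are universes of every degree:
\[
\frac{i:I\qquad f:\Fam(\Set)\to\Fam(\Set)}{\topu(i,f):\Univ(i)}
\]
and $|\topu(i,f)|$ is closed under $f$.
\item A universe has subuniverses of every degree that it computes to be
lower than its own:
\[
\frac{m:\Univ(i)\qquad j:I\qquad r:j\prec_{|m|}i\qquad
      g:\Fam_{|m|}\to\Fam_{|m|}}{\sub(m,j,r,g):\Univ(j)}
\]
and $|\sub(m,j,r,g)|$ is a subuniverse of $|m|$ closed under $g$.
\end{itemize}
Here ``is a universe'', ``is closed under'' and ``is a subuniverse''
abbreviate the constants and equations listed in
Definitions~\ref{def:universe} and~\ref{def:sub}. The theory $\SG_0$ is
obtained by omitting $f$, $g$ and the two closure conditions.
\end{definition}

We regard $\SG_0$ as a fragment of $\SG$ by taking $f$ and $g$ to be
identities. Neither theory has an eliminator for $U_m$. This is the usual
situation for Mahlo universes, whose natural eliminator is
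inconsistent~\cite{Pal98}.

\begin{example}[Constant gradings]
Suppose $R\,u$ does not depend on $u$. For $I=\one$ and the empty relation,
the rule says that $\Set$ has the Mahlo property. For $I=\mathsf2$ with
$0\prec1$, a universe of degree $1$ is a Mahlo universe. In general the rule
iterates the Mahlo property along a given well-founded relation, which is the
idea of the autonomous Mahlo universe~\cite{Set08}.
\end{example}

\begin{example}[Locally interpreted relations]
Let $\prec$ be a first-order definable relation on $\omega$.
Arai~\cite{Ara10} assigns degree $a$ to an admissible set $P$ if, whenever
$P\models b\prec a$, the set $P$ is $\Pi_2$-reflecting on the sets of degree
$b$. He reduces $\Pi_N$-reflection to iterations of this kind.
Definition~\ref{def:rule} has the same pattern, with the first-order formula
replaced by an arbitrary term $R$. Such a term can form $\W$-types over $u$,
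or further universes above $u$.
\end{example}

We can now state the main result. By a \emph{primitive recursive order} we
mean a primitive recursive relation on the natural numbers that is irreflexive
and transitive, provably in primitive recursive arithmetic. We write $\KPS$
for classical Kripke--Platek set theory with infinity, $\in$-induction for all
formulas, and $\Sigma_1$-separation.

\begin{theorem}[Main theorem]\label{thm:main}
For a primitive recursive order $<$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\SG_0$ proves that $<$ is well-founded.
\item $\SG$ proves that $<$ is well-founded.
\item $\KPS$ proves that $<$ is well-founded.
\item $\CA+\BI$ proves that $<$ is well-founded.
\end{enumerate}
\end{theorem}

The implication from (i) to (ii) is immediate. The equivalence of (iii) and
(iv) is known: $\KPS$ and $\CA+\BI$ prove the same sentences of second-order
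arithmetic (see Rathjen~\cite{Rat95,Rat99}). We prove that (iii) implies (i)
in Section~\ref{sec:lower}, and that (ii) implies (iii) in
Section~\ref{sec:upper}.

\begin{corollary}\label{cor:main}
The theories $\SG_0$, $\SG$ and $\CA+\BI$ have the same proof-theoretic
ordinal and the same $\Pi^0_2$ theorems. In particular, $\SG_0$ proves the
consistency of $\CA$ with full induction on the natural numbers.
\end{corollary}
\begin{proof}
The statement about ordinals is the case of linear orders in
Theorem~\ref{thm:main}. Given a primitive recursive predicate $\theta(n,k)$,
let $(n',k')$ precede $(n,k)$ if $n'=n$, $k'>k$, and $\theta(n,l)$ fails for
all $l<k'$. In all three theories this order is well-founded if and only if
$\forall n\exists k\,\theta(n,k)$. Indeed, a witness for $n$ bounds the second
components of all predecessors. Conversely, induction along the order shows
that if no $l<k$ is a witness for $n$ then some witness exists: either $k$ is
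a witness, or $(n,k+1)$ precedes $(n,k)$.

Bar induction implies $\omega$-model reflection~\cite[VIII.5]{Sim09}.
Applying it to a finite axiomatisation of $\Pi^1_2$-comprehension shows that
$\CA+\BI$ proves the consistency of $\CA$, which is a $\Pi^0_1$ sentence.
\end{proof}

\section{Stronger closure principles}\label{sec:closure}

Suppose that at each stage of a transfinite process some elements of a fixed
set $J$ are produced. Classically there is a stage at which nothing new
appears. In this section we prove a constructive form of this fact in $\SG_0$.

The idea is to use the degrees $\{\ast\}+J$. A universe places $j$ below
$\ast$ if $j$ is produced at its rank, and places $\ast$ below $j$ if it is
not. Each of these relations is well-founded, as no $j$ is on both sides of
$\ast$. Now take a universe of degree $\ast$, and suppose some $j$ is new at
its rank. It has a subuniverse of degree $j$. At the rank of that subuniverse
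$j$ is not produced, so there is a further subuniverse of degree $\ast$. By
Lemma~\ref{lem:rank} this cannot go on for ever.

As it stands, this argument proves only a doubly negated statement. To extract
positive information we replace falsity by an accessibility predicate. This is
a variant of the translations of Friedman~\cite{Fri78} and of Coquand and
Hofmann~\cite{CH99}.

\subsection{Truth values}

Fix a set $S$ of \emph{conditions} with a transitive relation
${<}:S\to S\to\Set$, not assumed to be well-founded. Write $\le$ for its
reflexive closure and $K(s)$ for ``$s$ is accessible''.

The downward closed predicates $P:S\to\Set$, ordered by inclusion
$\sqsubseteq$, form a Heyting algebra with set-indexed meets and joins. We
write $s\Vdash P$, read ``$s$ forces $P$'', for $P(s)$. Meets are pointwise,
and $s\Vdash P\to Q$ means that every $s'\le s$ forcing $P$ forces $Q$. The
predicate $K$ is downward closed. Put $\neg P=(P\to K)$, and let $\B$ be the
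large type of downward closed $P$ with $\neg\neg P\sqsubseteq P$.

As in any such Heyting algebra, $\B$ is a Boolean algebra with set-indexed
meets and joins. Meets and implications are inherited, the least element $0$
is $K$, and joins are given by $\neg\bigwedge\neg$. An equation between
elements of $\B$ will always mean inclusion in both directions. A condition
forcing both $P$ and $\neg P$ is accessible. The choice of $K$ also gives the
following.

\begin{lemma}\label{lem:later}
Let $P:\B$. If every $s'<s$ forces $P$, then $s$ forces $P$.
\end{lemma}
\begin{proof}
We show $s\Vdash\neg\neg P$. Let $s_1\le s$ force $\neg P$. Every $s_2<s_1$
forces both $P$ and $\neg P$, so it is accessible. Hence $s_1$ is accessible.
\end{proof}

\subsection{The closure theorem}

\begin{theorem}[Closure]\label{thm:closure}
The following is provable in $\SG_0$. Let $J:\Set$ and $A:\V\to J\to\B$ be
arbitrary, and put
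\[
\cl(t)=\bigwedge_{j:J}\Bigl(A(t,j)\to\bigvee_{t'\in t}A(t',j)\Bigr).
\]
Then there is a family $\ts$ of trees with $\bigvee_{t\in\ts}\cl(t)=1$.
\end{theorem}
\begin{proof}
\emph{The grading.} Take $I=S\times(\{\ast\}+J)$. For $u:\Fam(\Set)$ and $j:J$
define
\begin{align*}
(s',j)\prec_u(s,\ast)&\quad\text{iff}\quad s'<s\ \text{ and }\
   s'\Vdash A(\rk\,u,j),\\
(s',\ast)\prec_u(s,j)&\quad\text{iff}\quad s'<s\ \text{ and }\
   s'\Vdash\neg A(\rk\,u,j),
\end{align*}
and let no other pairs be related.

We check that $\prec_u$ is well-founded. Every step lowers the condition, so
a degree whose condition is $<$-accessible is $\prec_u$-accessible. Suppose
\[
(s'',\ast)\prec_u(s',j)\prec_u(s,\ast).
\]
Then $s''$ forces both $A(\rk\,u,j)$ and its negation, so $s''$ is accessible,
and hence so is $(s'',\ast)$. Thus all predecessors of predecessors of
$(s,\ast)$ are accessible, and therefore $(s,\ast)$ is. A degree $(s,j)$ has
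only predecessors of the form $(s',\ast)$, so it is accessible too.

\emph{The descent.} Write $\rk\,m$ for $\rk\,|m|$, and put
$G(t)=\cl(t)\vee\bigvee_{t'\in t}\cl(t')$. We prove by induction on $t:\V$
that
\begin{equation}\label{eq:descent}
\text{for all $s:S$ and $m:\Univ(s,\ast)$ with $\rk\,m=t$, we have }
s\Vdash G(t).
\end{equation}
Fix such $s$ and $m$. The truth value of ``$j$ is new at $t$'' is
\[
N_j=A(t,j)\wedge\bigwedge_{t'\in t}\neg A(t',j).
\]
Since $\bigvee_jN_j=\neg\cl(t)$, we have
$\bigwedge_j(N_j\to G(t))=\cl(t)\vee G(t)=G(t)$. So it suffices to take $j:J$
and $s_1\le s$ with $s_1\Vdash N_j$, and to show $s_1\Vdash G(t)$. By two
applications of Lemma~\ref{lem:later}, it is enough to show $s_3\Vdash G(t)$
whenever $s_3<s_2<s_1$.

We have $s_2<s$ and $s_2\Vdash A(\rk\,m,j)$, that is,
$(s_2,j)\prec_{|m|}(s,\ast)$. The rule gives a subuniverse $m'$ of $m$ of
degree $(s_2,j)$. By Lemma~\ref{lem:rank}, $\rk\,m'$ is an immediate subtree
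of $t$. As $s_3\Vdash N_j$, it follows that $s_3\Vdash\neg A(\rk\,m',j)$, that
is, $(s_3,\ast)\prec_{|m'|}(s_2,j)$. The rule now gives a subuniverse $m''$ of
$m'$ of degree $(s_3,\ast)$.

Since $m''$ is also a subuniverse of $m$, the tree $\rk\,m''$ and all its
immediate subtrees are immediate subtrees of $t$. Hence
$G(\rk\,m'')\sqsubseteq G(t)$, and the induction hypothesis gives
$s_3\Vdash G(\rk\,m'')$. This proves \eqref{eq:descent}.

Finally, let $\ts$ consist of the trees $\rk(\topu(s,\ast))$ for $s:S$,
together with their immediate subtrees. By \eqref{eq:descent} every condition
forces $\bigvee_{t\in\ts}\cl(t)$.
\end{proof}

\begin{example}[Inductive definitions that are not strictly positive]
Take $S=\one$ with the total relation. Then $K$ is empty, and $\B$ consists of
the $\neg\neg$-stable propositions. For any operator $\Phi$ on predicates
$J\to\B$, define by recursion $X(t)=\bigvee_{t'\in t}\Phi(X(t'))$, and take
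$A(t,-)=\Phi(X(t))$. Then $\cl(t)$ says that $X(t)$ is closed under $\Phi$. If
$\Phi$ is monotone, each $X(t)$ is contained in every $\Phi$-closed predicate,
and so $\bigvee_{t\in\ts}X(t)$ is the least fixed point of $\Phi$. Thus least
fixed points of arbitrary monotone operators on stable predicates are
definable in $\SG_0$. The next section uses the theorem without any
monotonicity.
\end{example}

\section{Application: An Interpretation of Classical Set Theory}
\label{sec:lower}

We now interpret $\KPS$ in $\SG_0$. Both $\Delta_0$-collection and
$\Sigma_1$-separation follow from $\Delta_0$-separation together with the
\emph{bounding} scheme
\begin{equation}\label{eq:bounding}
\exists b\,\forall c\;\forall x\in a\,
\bigl(\theta(x,c)\to\exists y\in b\;\theta(x,y)\bigr)
\qquad(\theta\text{ a $\Delta_0$ formula}),
\end{equation}
since for such a $b$ and for $x\in a$, the formula $\exists y\,\theta(x,y)$ is
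equivalent to $\exists y\in b\,\theta(x,y)$. We proceed in three steps.
\begin{enumerate}[label=(\roman*)]
\item We give $\Delta_0$ formulas truth values in $\B$.
\item Unbounded quantifiers would need large meets, which $\B$ lacks. We treat
them by a functional interpretation, under which \eqref{eq:bounding} follows
from Theorem~\ref{thm:closure}.
\item We take the conditions to be the elements of the given order, and read
off their accessibility.
\end{enumerate}
Until the last step, $S$ and $<$ are arbitrary as in
Section~\ref{sec:closure}. Inductions on formulas and derivations take place
in the metatheory.

\paragraph{Bounded Formulas}
A \emph{name} $a$ is a family of pairs $(p_i,a_i)$, each consisting of a
weight $p_i:\B$ and a name $a_i$. This inductive type is definable in $\ML$.
Put $\Pos(\supp(A,h))=\Sigma(i:A).\,\one+\Pos(h\,i)$ and
\[
\Name=\Sigma(t:\V).\,\Pos(t)\to\B .
\]
Then $\Name\cong\Fam(\B\times\Name)$, and the eliminator of $\V$ gives
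recursion and induction on names.

We take $\Delta_0$ formulas to be built from $=$ and $\in$ by $\neg$, $\vee$
and bounded $\forall$. For $a=(p_i,a_i)_i$ and $b=(q_k,b_k)_k$, the usual
clauses are
\begin{align*}
\inter{a=b}&=\bigwedge_i\Bigl(p_i\to\bigvee_k q_k\wedge\inter{a_i=b_k}\Bigr)
 \wedge\bigwedge_k\Bigl(q_k\to\bigvee_i p_i\wedge\inter{a_i=b_k}\Bigr),\\
\inter{b\in a}&=\bigvee_i p_i\wedge\inter{b=a_i},\qquad\qquad
\inter{\forall x\in a\;\theta(x)}=\bigwedge_i\bigl(p_i\to\inter{\theta(a_i)}\bigr),
\end{align*}
with $\neg$ and $\vee$ computed in $\B$. All meets and joins here are
set-indexed.

\begin{lemma}\label{lem:names}
\begin{enumerate}[label=(\roman*)]
\item The laws of equality and the axiom of extensionality have value $1$ for
all names. For $\Delta_0$ formulas $\theta$ we have
\[
\inter{a=b}\wedge\inter{\theta(a)}\sqsubseteq\inter{\theta(b)},\qquad
\inter{\forall x\in a\;\theta(x)}\wedge\inter{b\in a}\sqsubseteq\inter{\theta(b)}.
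\]
\item Write pairing, union, infinity or an instance of $\Delta_0$-separation
as $\exists b\,\theta(b)$ with $\theta$ in $\Delta_0$. For any names as
parameters there is a name $b$ with $\inter{\theta(b)}=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
These are the basic facts about Boolean-valued sets~\cite[Chapter~1]{Bel05}.
Their proofs use only induction on names and the laws of set-indexed meets and
joins, so they are available in $\ML$. The witnesses for (ii) are as follows.
A pair has its two members with weight $1$. The union of $a$ has the members
$a_{ik}$ of the $a_i$, with weights $p_i\wedge p_{ik}$. Separation by $\chi$
replaces $p_i$ by $p_i\wedge\inter{\chi(a_i)}$. For infinity, the name
$\check n$ has members $\check0,\dots,(n-1)\check{\ }$, and $\check\omega$ has
all the $\check n$ as members, always with weight $1$.
\end{proof}

\paragraph{Unbounded Quantifiers}
We use Shoenfield's functional interpretation~\cite{Sho67}, with families of
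witnesses in the manner of Diller and Nahm~\cite{DN74}. Interpretations of
this kind were given for Kripke--Platek set theory by Burr~\cite{Bur00} and
Ferreira~\cite{Fer14}, and for inductive definitions by Avigad and
Towsner~\cite{AT09}.

Consider the first-order language with an atomic formula $[\theta]$ for each
$\Delta_0$ formula $\theta$, and with $\neg$, $\vee$ and $\forall$ as
primitives. To each formula $\varphi$ we assign a type $X_\varphi$ of
\emph{challenges} and a type $Y_\varphi$ of \emph{answers}. Given names for
its free variables, we also assign a value $|\varphi|(x,y):\B$ to each
challenge and answer. For a family $\ys$ of answers we write
\[
\|\varphi\|(x,\ys)=\bigvee_{y\in\ys}|\varphi|(x,y).
\]
The definition is by recursion on $\varphi$:
\[
\begin{array}{llll}
\text{formula}&\text{challenges}&\text{answers}&\text{value}\\ \hline
{[\theta]}&\one&\one&\inter\theta\\[2pt]
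\varphi\vee\psi&X_\varphi\times X_\psi&Y_\varphi+Y_\psi&
 ((x,x'),\mathsf{inl}\,y)\mapsto|\varphi|(x,y)\\
 &&&((x,x'),\mathsf{inr}\,y)\mapsto|\psi|(x',y)\\[2pt]
\neg\varphi&X_\varphi\to\Fam(Y_\varphi)&X_\varphi&
 (h,x)\mapsto\neg\|\varphi\|(x,h\,x)\\[2pt]
\forall v\,\varphi(v)&\Name\times X_\varphi&Y_\varphi&
 ((a,x),y)\mapsto|\varphi(a)|(x,y)
\end{array}
\]
A family of answers to a disjunction amounts to a pair of families, one for
each disjunct. The types do not depend on the names assigned to the free
variables. By Lemma~\ref{lem:names}(i) and induction on $\varphi$, using
symmetry of equality in the case of negation,
\begin{equation}\label{eq:ext}
\inter{a=b}\wedge|\varphi(a)|(x,y)\sqsubseteq|\varphi(b)|(x,y).
\end{equation}

\begin{definition}
Given names for the free variables of $\varphi$, a \emph{solution} of
$\varphi$ is a function $h:X_\varphi\to\Fam(Y_\varphi)$ with
$\|\varphi\|(x,h\,x)=1$ for all $x$. The formula $\varphi$ is \emph{valid} if
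$\SG_0$ proves that it has a solution for every assignment of names.
\end{definition}

\begin{lemma}\label{lem:logic}
The valid formulas are closed under classical predicate logic. Moreover, for
a fixed assignment, solutions of $\varphi$ and $\neg\varphi\vee\chi$ yield a
solution of $\chi$.
\end{lemma}
\begin{proof}
We check the axioms and rules of Shoenfield's calculus, in its version for
$\forall$.

For the axiom $\neg\varphi\vee\varphi$, meet the challenge $(h,x)$ with $x$ on
the left and $h\,x$ on the right. For the axiom
$\neg\forall v\,\varphi(v)\vee\varphi(a)$, meet $(h,x)$ with $(a,x)$ on the
left and $h(a,x)$ on the right. In both cases the value has the form
$\neg P\vee P$.

For expansion, from $\varphi$ to $\psi\vee\varphi$, use the empty family on
the left. Associativity is a rearrangement. For contraction, from
$\varphi\vee\varphi$ to $\varphi$, pose the challenge $(x,x)$ and take the
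union of the two families returned. For $\forall$-introduction, from
$\varphi(v)\vee\psi$ to $\forall v\,\varphi(v)\vee\psi$ with $v$ not free in
$\psi$, meet $((a,x),x')$ using the solution for $v:=a$.

It remains to treat cut, from $\varphi\vee\psi$ and $\neg\varphi\vee\chi$ to
$\psi\vee\chi$. Let $(x',x'')$ be a challenge. For each $x:X_\varphi$, the
first solution applied to $(x,x')$ gives families $h\,x$ and $k\,x$ with
\[
\|\varphi\|(x,h\,x)\vee\|\psi\|(x',k\,x)=1 .
\]
The second solution applied to $(h,x'')$ gives families $\xs$ and $\zs$ with
\[
\bigvee_{x\in\xs}\neg\|\varphi\|(x,h\,x)\ \vee\ \|\chi\|(x'',\zs)=1 .
\]
Hence the families $\bigcup_{x\in\xs}k\,x$ and $\zs$ meet the challenge. For
the last claim of the lemma, let $h$ be the solution of $\varphi$ in the
second display.
\end{proof}

\begin{lemma}\label{lem:criteria}
Fix an assignment of names.
\begin{enumerate}[label=(\roman*)]
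\item A disjunction of atomic and negated atomic formulas has a solution if
its value, computed directly in $\B$, is $1$.
\item The formula $\exists b\,\forall c\,[\theta(b,c)]$ has a solution if for
every $F:\Name\to\Fam(\Name)$ there is a family $\bs$ of names with
\[
\bigvee_{b\in\bs}\ \bigwedge_{c\in F(b)}\inter{\theta(b,c)}=1 .
\]
\item The formula $\exists b\,[\theta(b)]$ has a solution if there is a family
$\bs$ with $\bigvee_{b\in\bs}\inter{\theta(b)}=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Give the unique answer to each disjunct. The value for $[\theta]$ is
$\inter\theta$. The value for $\neg[\theta]$ is the negation of a join of
copies of $\inter\theta$, and so it is at least $\neg\inter\theta$.

(ii) The formula is $\neg\forall b\,\neg\forall c\,[\theta]$. We ignore
factors $\one$, and put $Z=\Name\to\Fam(\one)$. A challenge is a function
$H:\Name\times Z\to\Fam(\Name)$. An answer is a pair $(b,z):\Name\times Z$,
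and its value is
\[
\neg\bigvee_{c\in H(b,z)}\neg\bigvee_{\ast\in z(c)}\inter{\theta(b,c)}.
\]
Let $z_1$ be constantly the one-element family. For $z=z_1$ the value is
$\bigwedge_{c\in H(b,z_1)}\inter{\theta(b,c)}$. So apply the hypothesis to
$F(b)=H(b,z_1)$, and answer with the pairs $(b,z_1)$ for $b\in\bs$.

(iii) Apply (ii) with a dummy variable $c$, and then Lemma~\ref{lem:logic}.
\end{proof}

\begin{lemma}\label{lem:found}
All instances of $\in$-induction are valid.
\end{lemma}
\begin{proof}
Write $\varphi^{<}(a)$ for $\forall b\,(\neg[b\in a]\vee\varphi(b))$. We show
that if $\varphi^{<}(a)\to\varphi(a)$ is valid, then so is $\varphi(a)$. The
scheme follows by applying this rule to the formula
$\forall v\,(\varphi^{<}(v)\to\varphi(v))\to\varphi(a)$.

We construct a solution of $\varphi(a)$ by recursion on the name
$a=(p_i,a_i)_i$. Let $h_i$ be a solution of $\varphi(a_i)$ for each $i$. By
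Lemma~\ref{lem:logic} it suffices to solve $\varphi^{<}(a)$. A challenge
consists of a name $b$, a challenge to $\neg[b\in a]$, and some
$x:X_\varphi$. Give the unique answer on the left and $\bigcup_ih_i\,x$ on the
right. By \eqref{eq:ext} the value is at least
$\neg\inter{b\in a}\vee\bigvee_i\inter{b=a_i}$, which is $1$.
\end{proof}

So far we have worked in $\ML$. Self-graded universes enter only in the next
lemma.

\begin{lemma}\label{lem:bounding}
For each $\Delta_0$ formula $\theta$, the formula
\[
\exists b\,\forall c\,
\bigl[\forall x\in a\,(\theta(x,c)\to\exists y\in b\;\theta(x,y))\bigr]
\]
is valid.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:criteria}(ii). Let $a=(p_j,a_j)_{j:J}$ and
$F:\Name\to\Fam(\Name)$. By recursion on $t:\V$, let $b_t$ be the name whose
members, each with weight $1$, are those of $\bigcup_{t'\in t}F(b_{t'})$. Put
\[
A(t,j)=\bigvee_{c\in F(b_t)}\inter{\theta(a_j,c)}.
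\]
Then $\bigvee_{t'\in t}A(t',j)=\inter{\exists y\in b_t\;\theta(a_j,y)}$. In
the notation of Theorem~\ref{thm:closure},
\begin{align*}
\cl(t)&=\bigwedge_{c\in F(b_t)}\ \bigwedge_{j:J}
  \inter{\theta(a_j,c)\to\exists y\in b_t\;\theta(a_j,y)}\\
&\sqsubseteq\bigwedge_{c\in F(b_t)}
  \inter{\forall x\in a\,(\theta(x,c)\to\exists y\in b_t\;\theta(x,y))}.
\end{align*}
That theorem gives a family $\ts$ with $\bigvee_{t\in\ts}\cl(t)=1$. The family
of the $b_t$ for $t\in\ts$ is as required.
\end{proof}

\begin{proposition}[Soundness]\label{prop:sound}
If $\KPS$ proves a $\Delta_0$ formula $\theta$, possibly with free variables,
then $\SG_0$ proves that $\inter\theta=1$ for every assignment of names.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:names}(i) and~\ref{lem:criteria}(i), the equality axioms,
extensionality, and the formulas
\[
[\neg\chi]\leftrightarrow\neg[\chi],\qquad
[\chi\vee\chi']\leftrightarrow[\chi]\vee[\chi'],\qquad
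[\forall x\in a\;\chi(x)]\wedge[b\in a]\to[\chi(b)]
\]
are valid, since each is logically equivalent to finitely many disjunctions of
literals. The formula
\[
\exists b\,\bigl[(b\in a\wedge\neg\chi(b))\vee\forall x\in a\;\chi(x)\bigr]
\]
is valid by Lemma~\ref{lem:criteria}(iii), applied to the family consisting of
the $a_i$ and the empty name.

Read formulas of set theory in the present language by bracketing their atoms
and writing bounded quantifiers as unbounded ones. By induction on $\chi$, the
valid formulas just listed imply $\chi\leftrightarrow[\chi]$ for every
$\Delta_0$ formula $\chi$. Therefore pairing, union, infinity and
$\Delta_0$-separation are valid by Lemmas~\ref{lem:names}(ii)
and~\ref{lem:criteria}(iii). So are $\in$-induction, by Lemma~\ref{lem:found},
and \eqref{eq:bounding}, by Lemma~\ref{lem:bounding}. By
Lemma~\ref{lem:logic}, every theorem of $\KPS$ is valid.

In particular $[\theta]$ is valid. This says that a join of copies of
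$\inter\theta$ is $1$, and so $\inter\theta=1$.
\end{proof}

\paragraph{Well-Foundedness}
We can now complete the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:main}, (iii) implies (i)]
Take $S=\N$, with the given order $<$ as the order on conditions. Let
$\chi(w,\vec g,r)$ be a $\Delta_0$ formula saying that $w$ is $\omega$, that
$\vec g$ are the graphs of functions on $w$ satisfying the finitely many
primitive recursion equations used to define $<$, and that $r$ is the
resulting order. By hypothesis, $\KPS$ proves
\begin{equation}\label{eq:wf}
\chi(w,\vec g,r)\ \wedge\ d\subseteq w\ \wedge\
\forall x\in d\,\exists y\in d\;\langle y,x\rangle\in r\ \to\ d=\emptyset .
\end{equation}
Assign $\check\omega$ to $w$. To $\vec g$ and $r$ assign the names that list,
with weight $1$, the tuples of the corresponding functions and relation of
type theory. The value $\inter{\check k=\check n}$ is $1$ if $k=n$ and $0$
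otherwise. Hence $\chi$ has value $1$, because the recursion equations hold in
type theory.

For $n:\N$, let $p_n:\B$ be the double negation of the predicate $s\le n$.
Assign to $d$ the name $(p_n,\check n)_{n:\N}$. Clearly
$\inter{d\subseteq w}=1$. Every $k<n$ forces $p_k$, so $n$ forces
$\bigvee_{k<n}p_k$ by Lemma~\ref{lem:later}. Since $p_n$ is the least element
of $\B$ forced by $n$, we get $p_n\sqsubseteq\bigvee_{k<n}p_k$. Thus the third
hypothesis of \eqref{eq:wf} has value $1$ as well.

By Proposition~\ref{prop:sound}, $\inter{d=\emptyset}=1$, which means that
$p_n\sqsubseteq K$ for all $n$. As $n\Vdash p_n$, every $n$ is accessible.
\end{proof}

\section{Comparison to $\KPS$: A Realisability Model}\label{sec:upper}

For the upper bound we model $\SG$ in $\KPS$. We interpret types as partial
equivalence relations (PERs), following Beeson~\cite{Bee85} and Griffor and
Rathjen~\cite{GR94}. We generate universes by non-monotone induction, as
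J\"ager and Studer~\cite{JS02} do for Mahlo universes in explicit mathematics.

The new difficulty is that $R$ has to be evaluated on a stage of the
induction before we know whether that stage will receive a code. We therefore
interpret an element of $\Set$ by an actual PER rather than by a numerical
code for one, and allow functions on $\Set$ to be $\Sigma_1$-definable.

\subsection{The base theory}

We argue in $\KPS$. Fix $X\subseteq\omega$. The class $L[X]$ satisfies
Kripke--Platek set theory~\cite{Bar75}. It also satisfies
$\Sigma_1$-separation. Indeed, a $\Sigma_1$ formula relativised to $L[X]$ is
still $\Sigma_1$, so it defines a subset of any given set. By collection the
witnesses lie in some $L_\beta[X]$, so this subset is in $L[X]$. We may
therefore work inside $L[X]$. There $\Sigma_1$ relations can be uniformised,
so the partial $\Sigma_1$ functions with parameters have an enumeration
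$\{F\}$ with the $s$-$m$-$n$ property.

We use $\Sigma_1$-separation only through the following lemma.

\begin{lemma}\label{lem:stop}
If $\sigma\mapsto Z_\sigma$ is a $\Sigma_1$-definable increasing sequence of
subsets of a fixed set, defined on all ordinals, then $Z_\sigma=Z_{\sigma+1}$
for some $\sigma$.
\end{lemma}
\begin{proof}
The union of the $Z_\sigma$ is a set by $\Sigma_1$-separation. By collection
it equals some $Z_\sigma$.
\end{proof}

A \emph{realiser} is a pair $(n,a)$ of a natural number and a set. Writing
$k\cdot n$ for Kleene application, we apply realisers by
\[
(k,F)\,(n,a)\simeq\bigl(k\cdot n,\ \{F\}(n,a)\bigr).
\]
Call a partial map on tuples of realisers \emph{effective} if the numerical
part of its result is partial recursive in the numerical parts of the
arguments, and the set part is a partial $\Sigma_1$ function of the whole
arguments. Application, componentwise pairing and projections, and case
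distinction on a numerical part are effective. Effective maps compose, and
they can be curried by using $s$-$m$-$n$ in each component. So we have
$\lambda$-abstraction and hence the recursion theorem.

A type is interpreted as a definable class PER on realisers, depending on the
context, with the standard clauses for $\Pi$, $\Sigma$, $+$ and equality
types. To interpret a constant it suffices to give an effective map that sends
related arguments to related results. Two kinds of type will be used.
\begin{itemize}
\item A PER $A$ on $\omega$, with domain $|A|$, gives a \emph{small} type,
which relates $(n,a)$ and $(n',a')$ if $n\mathrel{A}n'$.
\item A class $C$ gives a \emph{uniform} type, which relates $(n,a)$ and
$(n',a')$ if $a=a'\in C$.
\end{itemize}
We interpret $\Set$ as the uniform type of all PERs on $\omega$, each of which
denotes its small type.

Up to equality, a function from a small type $A$ to a uniform type $C$ is a
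set-theoretic function from the classes of $A$ to $C$. The translations in
both directions are $\Sigma_1$, by $\Sigma$-replacement. Hence $\Fam(\Set)$ is
isomorphic to the uniform type of \emph{concrete families}: pairs $(U,T)$
where $U$ is a PER on $\omega$ and $T$ assigns a PER on $\omega$ to each class
of $U$. In particular a realiser of a function on $\Fam(\Set)$ can be applied
to \emph{every} concrete family.

The set formers are the usual operations on PERs on $\omega$, which are total
and $\Sigma_1$. For $\W$ this follows by applying Lemma~\ref{lem:stop} to the
stages of its inductive definition. We interpret $\V$ as the uniform type of
well-founded trees $(A,h)$, where $A$ is a PER on $\omega$ and $h$ assigns a
tree to each class of $A$. The eliminators for $\N$, $\W$ and $\V$ come from
the recursion theorem. They are correct for any motive because $\KPS$ has
induction for all formulas. This interprets $\ML$.

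\subsection{Generating the universes}

Fix realisers for a grading $(I,R)$ and for $f:\Fam(\Set)\to\Fam(\Set)$. For a
concrete family $u$, write $j\prec_ui$ if the PER $R\,u\,j\,i$ is non-empty.
This relation is a $\Sigma_1$ function of $u$, and it respects the equality of
$I$. Induction along it holds for every set $P\subseteq|I|$ that is a union of
classes. To see this, apply the realiser of well-foundedness to the predicate
that is the total PER on $P$ and empty elsewhere. If $P$ is progressive, a
constant map realises the induction step.

Say that $(U',T')$ \emph{extends} $(U,T)$ if every class of $U$ is a class of
$U'$ and has the same decoding. In that case every class of $\Fam_{(U,T)}$ is
a class of $\Fam_{(U',T')}$.

For a concrete family $u=(U,T)$, let $\Phi(u)$ be the concrete family indexed
by the arguments of the constructors of a universe closed under $f$. Its index
PER is the disjoint sum of
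\begin{itemize}
\item four copies of $\one$, for the ground sets;
\item $U\times U$ for $+$, and $\Sigma(a:U).\,Ta\times Ta$ for $\Eq$;
\item three copies of $\Fam_u$, for $\Sigma$, $\Pi$ and $\W$;
\item $\Fam_u$ and $\Sigma(x:\Fam_u).\,\pi_0f(T_*x)$, for the index set and
the members of $f(T_*x)$.
\end{itemize}
The decoding is the one prescribed by the equations of
Definitions~\ref{def:universe} and~\ref{def:sub}(i). If $u'$ extends $u$, then
$\Phi(u')$ extends $\Phi(u)$, as one sees summand by summand.

We use the following terms for a concrete family $u=(U,T)$.
\begin{itemize}
\item $u$ is \emph{closed} if $\langle0,n\rangle\in|U|$ for each index $n$ of
$\Phi(u)$.
\item A \emph{request} at $u$ is an element $q=\langle j,g\rangle$ of the PER
$I\times(\Fam_u\to\Fam_u)$. It is \emph{answered} in $u$ if
$\langle1,q\rangle\in|U|$.
\item $u$ \emph{has degree} $i$ if it is closed and every request
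$\langle j,g\rangle$ at $u$ with $j\prec_ui$ is answered in $u$.
\end{itemize}
Now define $u_\sigma=(U_\sigma,T_\sigma)$ by $\Sigma$-recursion. Start with
the empty family and take unions at limits. At step $\sigma$, obtain
$u_{\sigma+1}$ from $u_\sigma$ by adding two kinds of code:
\begin{enumerate}[label=(\alph*)]
\item $\langle0,n\rangle$ for each index $n$ of $\Phi(u_\sigma)$, with
equality and decoding as in $\Phi(u_\sigma)$;
\item $\langle1,q\rangle$ for each unanswered request $q=\langle j,g\rangle$
at $u_\sigma$ such that $u_\sigma$ has degree $j$. These codes have the
equality of requests at $u_\sigma$, and they all decode to $U_\sigma$.
\end{enumerate}

\begin{lemma}\label{lem:stages}
For every ordinal $\sigma$:
\begin{enumerate}[label=(\roman*)]
\item $u_\sigma$ is a concrete family extending all earlier stages.
\item Let $q$ and $q'$ be equal requests at $u_\sigma$, and suppose that
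$\langle1,q\rangle$ was added at step $\tau<\sigma$. Then $q$ and $q'$ are
equal requests at $u_\tau$, and $\langle1,q'\rangle$ was added at step $\tau$
in the same class.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\sigma$. Part (i) is clear at zero and at limits. In
passing from $u_\sigma$ to $u_{\sigma+1}$, the old codes tagged $0$ form the
union of the $\Phi(u_\tau)$ for $\tau<\sigma$, and $\Phi(u_\sigma)$ extends
this union. The codes added by (b) are new, and by (ii) at $\sigma$ they come
from whole classes of requests. So (i) holds at $\sigma+1$.

For (ii), let $q=\langle j,g\rangle$ and $q'=\langle j',g'\rangle$, and let
$x,x'$ be equal in $\Fam_{u_\tau}$. Then $g\cdot x$ and $g'\cdot x'$ are equal
in $\Fam_{u_\sigma}$. Since $q$ was a request at $u_\tau$, the number
$g\cdot x$ lies in $\Fam_{u_\tau}$. By (i) its class is the same at both
stages, so $g\cdot x$ and $g'\cdot x'$ are equal in $\Fam_{u_\tau}$. Hence $q$
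and $q'$ are equal requests at $u_\tau$. As $q$ was unanswered in $u_\tau$, so
was $q'$, by (ii) at $\tau$. Therefore both were added by (b), in the same
class.
\end{proof}

By Lemma~\ref{lem:stop} there is a least step $\sigma^*$ at which no new code
is added.

\begin{lemma}\label{lem:alldegrees}
The family $u_{\sigma^*}$ has every degree.
\end{lemma}
\begin{proof}
Write $u=u_{\sigma^*}$. It is closed, because (a) adds nothing new. We use
induction along $\prec_u$. Suppose that $u$ has every degree $j\prec_ui$, and
let $\langle j,g\rangle$ be a request at $u$ with $j\prec_ui$. If it were
unanswered, then (b) would add a new code. So $u$ has degree $i$.
\end{proof}

\begin{proposition}\label{prop:real}
The interpretation extends to $\SG$. That is, for each derivable judgement of
$\SG$, the theory $\KPS$ proves that it holds in the model over $L[X]$, for
every $X\subseteq\omega$.
\end{proposition}
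\begin{proof}
Let $\Univ(i)$ be the uniform type of those sequences
$m=(u_\tau)_{\tau\le\sigma}$, generated as above from some $f$, whose last
term has degree $i$. Put $|m|=u_\sigma$. Since $u_\sigma$ is closed, the map
$n\mapsto\langle0,n\rangle$ on the summands of $\Phi(u_\sigma)$ makes it a
universe closed under $f$.

Let $\topu(i,f)$ be the sequence for $f$ up to $\sigma^*$. It lies in
$\Univ(i)$ by Lemma~\ref{lem:alldegrees}, and it is a $\Sigma_1$ function of
the realisers of $I$, $R$ and $f$. Equal realisers give the same sequence.

Now let $m=(u_\tau)_{\tau\le\sigma}$, $j$, $r$ and $g$ be arguments of $\sub$,
and identify $j$ and $g$ with their numerical parts. The existence of $r$
shows that $j\prec_{u_\sigma}i$. So the request $q=\langle j,g\rangle$ is
answered, and $\langle1,q\rangle$ was added at a unique step $\tau<\sigma$.
Let $\sub(m,j,r,g)$ be the initial segment of $m$ ending with $u_\tau$. By
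(b), $u_\tau$ has degree $j$ and $g$ realises a function
$\Fam_{u_\tau}\to\Fam_{u_\tau}$. We can therefore take
\[
c=\langle1,q\rangle,\qquad e=\mathrm{id},\qquad\hat g=g,
\]
and the equations of Definition~\ref{def:sub} hold. By
Lemma~\ref{lem:stages}(ii), all these operations respect equality of $j$ and
$g$. Their numerical parts do not depend on $m$ and their set parts are
$\Sigma_1$, so they are effective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, (ii) implies (iii)]
Suppose $\SG$ proves that $<$ is well-founded. In $\KPS$, let
$X\subseteq\omega$ be progressive along $<$, and form the model over $L[X]$.
Primitive recursive terms denote the intended functions, so the set $k<n$ is
non-empty in the model exactly when $k<n$. Let $P(n)$ be the total PER if
$n\in X$ and the empty PER otherwise. A constant map realises the
progressiveness of $P$. By Proposition~\ref{prop:real} every $P(n)$ is
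non-empty, so $X=\omega$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. The model also extracts
programs: the numerical part of the realiser of a closed term of type
$\N\to\N$ is an index of the recursive function it denotes.

\section{Existence of a Set-Theoretic Model, and Canonicity}\label{sec:model}

Dybjer and Setzer~\cite{DS99} interpret $\Set$ as $V_\kappa$ for a Mahlo
cardinal $\kappa$, with types as sets and with full function spaces. We use
the same interpretation with $\kappa$ weakly compact. The property we need
follows from $\Pi^1_1$-indescribability~\cite{Kan03}: given fewer than
$\kappa$ stationary subsets of $\kappa$, there are stationarily many
inaccessible $\alpha<\kappa$ in which all of them are stationary.

\begin{lemma}\label{lem:wc}
Let $\kappa$ be weakly compact, let $I\in V_\kappa$, and let $\prec_\alpha$ be
a well-founded relation on $I$ for each $\alpha<\kappa$. By recursion on
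$\alpha$, put $\alpha\in M_i$ if $\alpha$ is inaccessible and $M_j\cap\alpha$
is stationary in $\alpha$ for all $j\prec_\alpha i$. Then every $M_i$ is
stationary in $\kappa$.
\end{lemma}
\begin{proof}
Let $J$ be the set of those $j$ for which $M_j$ is stationary in $\kappa$. The
union of the other $M_j$ is non-stationary. So there is an inaccessible
$\alpha$ outside this union such that $M_j\cap\alpha$ is stationary in
$\alpha$ for every $j\in J$.

We show $\alpha\in M_i$ by induction along $\prec_\alpha$. If $\alpha\in M_j$
for all $j\prec_\alpha i$, then all these $j$ belong to $J$, and so
$\alpha\in M_i$. Thus $\alpha$ lies in every $M_i$, and by the choice of
$\alpha$ we have $J=I$.
\end{proof}

\begin{theorem}\label{thm:setmodel}
If $\kappa$ is weakly compact, the interpretation of $\ML$ with
$\Set=V_\kappa$ extends to $\SG$. In particular $\SG$ is then consistent with
excluded middle.
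\end{theorem}
\begin{proof}
Let $u_\alpha$ be the family indexed by $V_\alpha$ whose decoding is the
inclusion into $V_\kappa$. For inaccessible $\alpha$ it is a universe, and
$\Fam_{u_\alpha}$ is the set of families belonging to $V_\alpha$. Given a
grading, apply Lemma~\ref{lem:wc} to the relations $\prec_{u_\alpha}$. Put
$\Univ(i)=M_i$ and $|\alpha|=u_\alpha$.

For any $f$, the families in $V_\alpha$ are closed under $f$ for a club of
$\alpha<\kappa$. Let $\topu(i,f)$ be the least $\alpha\in M_i$ with this
closure property. If $\alpha\in M_i$ and $j\prec_{u_\alpha}i$, then
$M_j\cap\alpha$ is stationary in $\alpha$. So for any $g$ we may let
$\sub(\alpha,j,r,g)$ be the least $\alpha'\in M_j\cap\alpha$ such that the
families in $V_{\alpha'}$ are closed under $g$. Take $c=V_{\alpha'}$, let $e$
be the inclusion, and let $\hat f$ and $\hat g$ be restrictions.
\end{proof}

Our last result shows that the new constants never block the evaluation of a
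closed natural number. We glue the syntax to the set-theoretic model, which
has already made all the choices of subuniverses.

\begin{theorem}[Canonicity]
Assume that there is a weakly compact cardinal. Then every closed term of type
$\N$ in $\SG$ is judgementally equal to a numeral.
\end{theorem}
\begin{proof}
First modify the model of Theorem~\ref{thm:setmodel} so that each set carries
an ordinal \emph{bound}. Thus $\Set=V_\kappa\times\kappa$, and the elements of
$(A,\beta)$ are those of $A$. The universe $u_\alpha$ is now indexed by
$V_\alpha\times\alpha$, with bound $\alpha$. The bounds produced by the set
formers will be chosen below. The proof of Theorem~\ref{thm:setmodel} goes
through provided that, for inaccessible $\alpha\le\kappa$, arguments in
$V_\alpha$ yield a bound below $\alpha$.

A \emph{predicate} on a closed type $D$ and a set $A$ assigns a set of
\emph{witnesses} to each pair $(d,x)$, where $d$ is a closed term of $D$
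modulo judgemental equality and $x\in A$. We use the gluing
construction~\cite{Coq19,KHS19} for these predicates, over the product of the
term model and the modified set model. The framework, the set formers and $\V$
have their standard predicates. In particular, $\N$ has a witness at $(d,n)$
exactly when $d$ equals the numeral for $n$. Once all constants have been
given witnesses satisfying their equations, every closed term has a witness,
and the theorem follows.

A witness for $\Set$ at $(D,(A,\beta))$ is a predicate on $D$ and $A$ with all
its values in $V_\beta$. We choose the bound produced by a set former to be
the least ordinal that accommodates its standard predicate, for all closed
syntactic arguments and all witnesses for the arguments. If the semantic
arguments lie in $V_\alpha$ with $\alpha$ inaccessible, there are fewer than
$\alpha$ such choices, and each gives a predicate in $V_\alpha$. So the bound
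is below $\alpha$, as required.

It remains to treat Definition~\ref{def:rule}. Give $\Univ(i)$ the predicate
with exactly one witness everywhere, so that $\topu$ and $\sub$ need no
argument. Let $m$ be a closed name, paired with an ordinal $\alpha$. Define a
witness for $U_m$ at $(a,x)$, where $x\in V_\alpha\times\alpha$, to be a
witness for $\Set$ at $(T_m\,a,x)$. These witnesses form a set in $V_\alpha$,
in agreement with the bound $\alpha$. Let $T_m$ act as the identity on
witnesses.

A witness for a code is now the same thing as a witness for its decoding, and
likewise for a family of codes. Each remaining constant produces a code or a
family of codes whose decoding is prescribed, both in the syntax and in the
set model. For the operations of Definition~\ref{def:universe} this is their
decoding equation. For the others, in the notation of
Definition~\ref{def:sub}, we have
\[
T_*(\hat f\,x)=f(T_*x),\qquad Tc=U',\qquad T(e\,a)=T'a,\qquad
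T'_*(\hat g\,x)=T_*(g(e_*x)).
\]
In each case, in the order listed, we take the witness already given for the
right-hand side. The decoding equations then hold by construction. So does
$e_*\circ\hat g=g\circ e_*$, because $e$ acts as the identity on witnesses.
\end{proof}

\section{Conclusions and Future Work}\label{sec:conclusion}

We have shown that letting a universe compute its own order on degrees takes
Martin-L\"of type theory to exactly the strength of $\CA+\BI$. The rule has
the usual form of a rule for universes. It preserves canonicity, it is
compatible with excluded middle, and it has a realisability model in which
every set is a PER on the natural numbers. Theorem~\ref{thm:main} therefore
reduces $\Pi^1_2$-comprehension with bar induction to a type theory without
impredicative quantification and without fixed point axioms.

Whether the rule is constructively \emph{evident} is a separate question,
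which our theorems do not settle. If one accepts Rathjen's analysis of
predicativity~\cite{Rat05}, then Corollary~\ref{cor:main} shows that the rule
is not predicative, and hence that the properties just listed do not suffice
to make a universe predicative. Conversely, a justification of $\SG_0$,
perhaps along the lines of the extended predicative Mahlo
universe~\cite{DS24}, would give a constructive consistency proof for
$\CA+\BI$. It would only have to account for the gradings used in
Theorem~\ref{thm:closure}.

Two mathematical problems remain. First, the positive inductive-recursive
definitions of \cite{GMN15} depend functorially on families, and one can ask
the same of a grading. Then $j\prec_{u'}i$ implies $j\prec_ui$ for each
subuniverse $u'$ of $u$, so the degrees of nested subuniverses descend along a
single well-founded relation. Our upper bound applies to such gradings, but
our lower bound does not, and we do not know their strength. Second, we have
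worked in extensional type theory throughout. An implementation would call for
an intensional version of the rule, with a proof of normalisation.

\end{document}
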